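\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Asymmetric hydroelastic solitary waves]{Asymmetric and overhanging\\ hydroelastic solitary waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two-dimensional irrotational solitary waves beneath an elastic sheet need not be symmetric and need not be graphs. The sheet obeys the Cosserat model without prestress, and the depth is infinite or exceeds $2\sqrt2$ flexural lengths. At each speed in a set of density one at zero, we construct infinitely many asymmetric overhanging solitary waves of finite energy, indexed by binary words. At every sufficiently small speed, we construct a symmetric overhanging wave. The waves are chains of widely separated, nearly reflected pairs of static folds. A joint reduction in the phases and positions of the folds balances the interaction of their tails against the derivative of the kinetic energy of the flow. All estimates needed for this balance are uniform in the number of folds.
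\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

This paper constructs solitary hydroelastic waves that have no axis of symmetry and whose surfaces overhang. Both phenomena have been seen in numerical computations. To our knowledge, neither has been established rigorously for solitary hydroelastic waves.

We consider steady irrotational flow of an ideal fluid of density $\rho$, under gravity $g$, beneath a massless sheet of flexural rigidity $\mathcal D$. We use the model of Toland \cite{To} and Plotnikov and Toland \cite{PT} in the form studied in \cite{GP,GHW}. The unit of length is $l=(4\mathcal D/\rho g)^{1/4}$ and the unit of speed is $(gl/4)^{1/2}$. In the frame of a wave of speed $c>0$, the sheet is a curve $\gamma=X+\ii Y$ parametrized by arclength $s$, with $\gamma'=e^{\ii\theta}$ and curvature $\kappa=\theta'$. The fluid occupies the region $\Omega$ between the curve and the bed $y=-d$, where $d=\infty$ is allowed. The relative stream function is $c(y-\psi)$, where $\psi$ is bounded and
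\begin{equation}\label{1-1}
\Delta\psi=0\ \text{ in }\Omega,\qquad \psi=y\ \text{ on }\gamma(\R),\qquad \psi=0\ \text{ on }y=-d\ \text{ if }d<\infty.
\end{equation}
Bernoulli's condition reads
\begin{equation}\label{1-2}
\kappa''+\tfrac12\kappa^3+4Y+c^2Q[\gamma]=0,\qquad Q[\gamma]:=\tfrac12\bigl(|e_2-\nabla\psi|^2-1\bigr)\circ\gamma .
\end{equation}
By a \emph{solitary wave} we mean a smooth nonflat solution of \eqref{1-1}--\eqref{1-2} for which $\gamma$ is injective, $\inf Y>-d$, $Y\in H^4(\R)$, $\theta\in H^3(\R)$, $\nabla\psi\in L^2(\Omega)$, and $\nabla\psi\to0$ at infinity. Such a wave has finite energy. It is \emph{symmetric} if its surface is invariant under reflection in a vertical line, and \emph{overhanging} if $\cos\theta<0$ somewhere.

The existence theory for these equations in \cite{GHW,AG} concerns small graphs over a finite bed. Groves, Hewer, and Wahl\'en \cite{GHW} minimize the energy at small fixed impulse. They require the associated nonlinear Schr\"odinger equation to be focusing, which numerically restricts the depth to less than about $233$ flexural lengths $(\mathcal D/\rho g)^{1/4}$. Ahmad and Groves \cite{AG} obtain symmetric envelope waves in the focusing regime by spatial dynamics.

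Computations show a much larger solution set. After the work of Milewski, Vanden-Broeck, and Wang \cite{MVW} on a related elastic law, Guyenne and P\u ar\u au \cite{GP} computed deep-water solitary waves for \eqref{1-1}--\eqref{1-2}, including overhanging ones at low speed. Gao, Wang, and Vanden-Broeck \cite{GWV} found asymmetric waves with several packets; see \cite{GVW} for finite depth. This contrasts with supercritical gravity solitary waves, which are symmetric by a theorem of Craig and Sternberg \cite{CS}. For other water-wave models, the closest rigorous results are the small multi-troughed capillary--gravity waves of Buffoni, Groves, and Toland \cite{BGT}, which rest on a center manifold in finite depth, and the overhanging solitary gravity waves of D\'avila, del Pino, Musso, and Wheeler \cite{DDMW}, which are symmetric and have constant vorticity.

Our starting point is zero speed, as in the work of Du and Zou \cite{DZ} on capillary--gravity waves carrying a vortex. They continue a branch from a singular zero-speed end, and show that a bounded sequence of waves can lose compactness only by shedding finitely many reflected pairs of profiles. Where their linearization degenerates, they solve the complementary equations with position and speed left free, and impose a scalar drift equation afterwards. We use separated reflected pairs as an ansatz near zero speed. Our reduction proceeds in a similar order, with the phases and positions of the profiles as free parameters. No theorem of \cite{DZ} is used.

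The profiles are the explicit equilibria of a floating sheet found by Diamant and Witten \cite{DW1}, and extended to a continuous family by Rivetti \cite{Ri}; see also \cite{DW2} for the underlying symmetry and \cite{GK} for computations of static states with many folds. Matching orbit segments through their jumps is the method of Lin \cite{Lin}. The coding of orbits by their turns around a saddle-focus goes back, for Hamiltonian systems, to Devaney \cite{De}. Here the static problem is integrable, so the transversality required in \cite{De} fails, and the perturbation $Q$ is nonlocal. The main new steps are to show that a sufficiently long arc of folds is embedded, that the flow removes the degeneracy along this arc, and that the horizontal fluid forces do not accumulate along a chain.

\subsection{Main results}
For $\varphi\in\R$, the static \emph{fold} of phase $\varphi$ has inclination
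\begin{equation}\label{1-3}
\theta_\varphi(s):=4\arctan\frac{\sin(s+\varphi)}{\cosh s}.
\end{equation}
Throughout, a fold is such a shape of the sheet, not a turning point of a solution curve.

\smallskip
\noindent\textit{Asymmetry and multiplicity at a fixed speed.}
The gap between consecutive pairs of folds can be given either of two lengths, which differ by about $2\pi$. A binary word records these choices.

\begin{theorem}[Infinitely many asymmetric waves]\label{thm1-1}
Fix $d\in(2,\infty]$. There is a closed discrete $\pi$-periodic set $\mathcal E\subset\R$ such that, for each $\delta>0$, there are $c_\delta,C_\delta>0$ with the following property. Suppose that
\begin{equation}\label{1-4}
0<c<c_\delta,\qquad \dist(\log c^2,\mathcal E)\ge\delta .
\end{equation}
Then for every $n\ge1$ and every word $k\in\{0,1\}^{n-1}$ there is a solitary wave $\gamma^k$ of speed $c$, and the following statements hold.
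\begin{enumerate}
\item[(i)] There are centers $s_1<\dots<s_{2n}$ and phases $\varphi_1,\dots,\varphi_{2n}$ such that
\[
\bigl|s_{j+1}-s_j-\log c^{-2}\bigr|\le C_\delta,\qquad
\Bigl\|\theta-\sum_{j=1}^{2n}\theta_{\varphi_j}(\cdot-s_j)\Bigr\|_{L^\infty}\le C_\delta c^2 .
\]
Moreover $3\pi/4<|\theta(s_j)|<5\pi/4$, so the wave overhangs at every center.
\item[(ii)] Waves with different words are not translates of one another.
\item[(iii)] If $k$ is not a palindrome, then $\gamma^k$ is not symmetric.
\end{enumerate}
In particular, the speeds at which there are infinitely many distinct asymmetric overhanging solitary waves include a set of Lebesgue density one at $c=0^+$.
\end{theorem}

\noindent\textit{Overhanging waves at every small speed.}
In the symmetric class no speeds need to be excluded.

\begin{theorem}[A reflected pair at every small speed]\label{thm1-2}
Fix $d\in(2,\infty]$. There is $c_0>0$ such that, for every $0<c<c_0$, there is a symmetric overhanging solitary wave of speed $c$. It satisfies Theorem~\ref{thm1-1}{\rm(i)} with $n=1$, $\varphi_2=-\varphi_1$, and a constant depending only on $d$.
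\end{theorem}

We do not know whether the exclusion of $\mathcal E$ in Theorem~\ref{thm1-1} is necessary. We also make no claim that these waves are stable, or that they lie on the branches computed in \cite{GWV}. The proofs use no computation beyond a few values of elementary functions, which are displayed.

\subsection{Notation and conventions}
\begin{itemize}
\item We identify $\R^2$ with $\mathbb C$. The normal $\mathbf n:=\ii e^{\ii\theta}$ points to the left of the curve, out of the fluid. The region above the curve is called the air.
\item We write $\eps:=c^2$, $\lambda:=\kappa'$, $U:=(Y,\theta,\kappa,\lambda)$, and $\Pi U:=(Y,\theta)$. The subscript $\varphi$ refers to a static fold, and in its formulas $t:=s+\varphi$.
\item We set $a_\pm:=\max\{\pm a,0\}$. The $C^{1/2}$ norm includes the supremum norm. The depth $d\in(2,\infty]$ is fixed, and constants may depend on it.
\end{itemize}

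\subsection{Organization of the paper}
Section~\ref{sec2} describes the static folds and finds an arc of embedded ones. Section~\ref{sec3} estimates the flow and shows that its kinetic energy depends nontrivially on the phase. Section~\ref{sec4} reduces the problem for a chain of folds to finitely many equations. Section~\ref{sec5} solves these equations and proves both theorems.

\section{The static folds}\label{sec2}
We first verify the known explicit equilibria and compute the interaction of two distant ones. We then turn to self-intersection.

\subsection{Explicit formulas and first integrals}
Set
\begin{equation}\label{2-1}
w:=\cosh s+\ii\sin t,\qquad \gamma_\varphi(s):=s-2w'/\bar w .
\end{equation}
In components,
\begin{equation}\label{2-2}
X_\varphi=s-\frac{\sinh2s-\sin2t}{\cosh^2s+\sin^2t},\qquad
Y_\varphi=-2\,\frac{\cosh s\cos t+\sinh s\sin t}{\cosh^2s+\sin^2t}.
\end{equation}
These curves have the symmetries
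\begin{equation}\label{2-3}
\gamma_{-\varphi}(-s)=-\overline{\gamma_\varphi(s)},\qquad
\gamma_{\pi-\varphi}(-s)=-\gamma_\varphi(s),\qquad
\gamma_{\varphi\pm\pi}=\overline{\gamma_\varphi}.
\end{equation}

\begin{lemma}\label{lem2-1}
We have $\gamma_\varphi'=e^{\ii\theta_\varphi}$, $|\gamma_\varphi(s)-s|\le2$, and $\kappa_\varphi''+\frac12\kappa_\varphi^3+4Y_\varphi=0$. The normal velocity of the family is
\begin{equation}\label{2-4}
V_\varphi:=\partial_\varphi\gamma_\varphi\cdot\mathbf n=\tfrac12\sin\theta_\varphi+\tfrac14\lambda_\varphi .
\end{equation}
\end{lemma}

\begin{proof}
The function $w$ satisfies $w''=\bar w$ and $2|w'|^2=w^2+\bar w^2$. Hence
\[
\gamma_\varphi'=-1+2|w'|^2/\bar w^2=w^2/\bar w^2=e^{\ii\theta_\varphi}.
\]
Put $p:=w'/w=p_1+\ii p_2$ and $\omega:=\bar w/w=e^{-\ii\theta_\varphi/2}$. Then $|p|^2=\re\omega\le1$, which gives $|\gamma_\varphi-s|\le2$. Moreover,
\[
\kappa=4p_2,\qquad Y=2\im(\omega\bar p),\qquad p'=\omega-p^2,\qquad p''=\omega\bar p-3\omega p+2p^3 .
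\]
Since $\im p^3=3|p|^2p_2-4p_2^3$, we obtain
\[
\kappa''+\tfrac12\kappa^3+4Y=12\im\bigl(\omega(\bar p-p)\bigr)+24|p|^2p_2=24p_2\bigl(|p|^2-\re\omega\bigr)=0 .
\]
Finally, $2\partial_\varphi w=w'-\bar w'$ and $2\partial_\varphi w'=\bar w-w$. Therefore
\[
e^{-\ii\theta}\partial_\varphi\gamma_\varphi=\frac{\bar w(w-\bar w)+|w'|^2-(w')^2}{w^2}=\tfrac12(1-\omega^2)+p',
\]
and the imaginary part is \eqref{2-4}.
\end{proof}

The static equation is equivalent to the force balance
\begin{equation}\label{2-5}
\bigl[(\tfrac12\kappa^2+\ii\lambda)e^{\ii\theta}\bigr]'=-4\ii Y\gamma' .
\end{equation}
With a prescribed function $f$ in place of $Q[\gamma]$, equation \eqref{1-2} becomes
\begin{equation}\label{2-6}
U'=F(U)-\eps fe_4,\qquad F(U):=\bigl(\sin\theta,\ \kappa,\ \lambda,\ -\tfrac12\kappa^3-4Y\bigr).
\end{equation}
The eigenvalues of $DF(0)$ are $\pm1\pm\ii$. Define $H:=H_1+\ii H_2$ by
\[
H_1:=\tfrac12\kappa^2\cos\theta-\lambda\sin\theta-2Y^2,\qquad
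H_2:=\tfrac14\lambda^2+\tfrac1{16}\kappa^4+2Y\kappa+2(\cos\theta-1).
\]
Differentiation along a solution of \eqref{2-6} gives
\begin{equation}\label{2-7}
H_1(U)'=\eps f\sin\theta,\qquad H_2(U)'=-\tfrac12\eps f\lambda .
\end{equation}
In particular $H(U_\varphi)\equiv0$.

\begin{lemma}\label{lem2-2}
There is $R>0$ such that, for every $\varphi$, the matrices
\begin{equation}\label{2-8}
\frac{\partial(Y_\varphi,\theta_\varphi)}{\partial(s,\varphi)}(\pm R),\qquad
\frac{\partial(H_1,H_2)}{\partial(\kappa,\lambda)}\bigl(U_\varphi(\pm R)\bigr)
\end{equation}
are invertible. As $\ell\to\infty$, uniformly in $\varphi,\tilde\varphi$ and with $\chi:=\ell+\varphi-\tilde\varphi$,
\begin{equation}\label{2-9}
H\bigl(U_\varphi(\ell/2)+U_{\tilde\varphi}(-\ell/2)\bigr)=-256e^{-\ell}(\sin\chi+\ii\cos\chi)+O(e^{-2\ell}).
\end{equation}
\end{lemma}

\begin{proof}
As $s\to\pm\infty$, formulas \eqref{1-3} and \eqref{2-2} give
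\[
\theta_\varphi=8e^{-|s|}\sin t+O(e^{-3|s|}),\qquad Y_\varphi=-4e^{-|s|}(\cos t\pm\sin t)+O(e^{-3|s|}).
\]
These expansions are uniform in $\varphi$ and may be differentiated in $s$ and $\varphi$. The two determinants in \eqref{2-8}, evaluated at $s$, are therefore $\pm32e^{-2|s|}$ and $\mp64e^{-2|s|}$, up to $O(e^{-4|s|})$. Any large $R$ will do.

Next put $z_1:=\kappa+2\ii Y$ and $z_2:=\lambda+2\ii\theta$, so that
\[
H(U)=\tfrac12z_1^2+\tfrac\ii4z_2^2+O(|U|^4).
\]
Along $U_\varphi$ we have $z_1=8(1-\ii)e^{\mp(s+\ii t)}$ and $z_2=\mp16e^{\mp(s+\ii t)}$, up to $O(e^{-3|s|})$. At the point in \eqref{2-9}, the leading terms are $z_1=8(1-\ii)(a+\tilde a)$ and $z_2=16(\tilde a-a)$, where $a=e^{-(1+\ii)\ell/2-\ii\varphi}$ and $\tilde a=e^{-(1+\ii)\ell/2+\ii\tilde\varphi}$. They contribute $-256\ii a\tilde a=-256\ii e^{-\ell-\ii\chi}$ to $H$.
\end{proof}

\subsection{Embedded folds}
Not every fold is a possible surface: according to \cite{DW1}, the symmetric fold $\gamma_0$ lies just beyond self-contact. We will need embeddedness on all of $[\pi/4,3\pi/4]$, because the length of this interval is used in Lemma~\ref{lem5-1}.

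Write $u:=\sin t/\cosh s$, so that $\theta_\varphi=4\arctan u\in[-\pi,\pi]$. The height $Y_\varphi$ is strictly monotone between consecutive points $t=j\pi$, and
\begin{equation}\label{2-10}
Y_\varphi=\frac{2(-1)^{j+1}}{\cosh(j\pi-\varphi)}\qquad\text{at }t=j\pi .
\end{equation}
Let $-\pi/4\le\varphi\le3\pi/4$. The \emph{middle arc} $\mathcal M_\varphi$, given by $0\le t\le\pi$, climbs across the open strip
\[
-2/\cosh\varphi<y<2/\cosh(\pi-\varphi)
\]
and divides it into a left and a right part. By \eqref{2-10}, the \emph{tail} $\mathcal T_\varphi$, given by $t>\pi$, lies in this open strip. On the tail $s\ge t-3\pi/4$, so
\begin{equation}\label{2-11}
|u|\le2e^{3\pi/4-t}|\sin t|\le\sqrt2e^{-\pi/2}<\tan\frac\pi8,\qquad\text{and hence}\quad|\theta_\varphi|<\frac\pi2 .
\end{equation}
Thus each of the two arcs is injective. Since the tail extends to $x=+\infty$, the arcs are disjoint exactly when the tail lies in the right part of the strip.

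\begin{lemma}\label{lem2-3}
The arcs $\mathcal M_{3\pi/4}$ and $\mathcal T_{3\pi/4}$ are disjoint.
\end{lemma}

\begin{proof}
By \eqref{2-3}, we may take $\varphi=\pi/4$ and show that the arc $s<-\pi/4$ misses the arc $-\pi/4\le s\le3\pi/4$. On the first arc $|\theta|<\pi/2$, so
\[
X<X(-\pi/4)=2\tanh(\pi/4)-\pi/4<2/3=X(0).
\]
On $[-\pi/4,0]$ the angle $\theta$ increases within $[0,\pi]$. Hence $X$ is concave there, and $X\ge X(-\pi/4)$.

It remains to separate the arcs $s<-\pi/4$ and $0\le s\le3\pi/4$. We use $\xi:=X+Y$, for which $\xi'=\sqrt2\cos(\theta-\pi/4)$. On these arcs, $\xi'<0$ exactly when
\[
u<-\tan(\pi/16)=-0.1989\ldots\qquad\text{or}\qquad u>\tan(3\pi/16)=0.6681\ldots
\]
The function $\log|u|$ is concave between consecutive zeros of $u$. To three decimal places, \eqref{1-3} and \eqref{2-2} give
\[
\begin{array}{c|cccccc}
s&-2.4&-2.2&-\pi/4&0&0.9&1\\ \hline
u&-0.180&-0.216&0&0.707&0.693&0.633\\
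\xi&-0.819&&-0.984&&&-0.703\\
\xi'&0.104&&&&&0.139
\end{array}
\]
On $[0,3\pi/4]$, log-concavity shows that $\xi$ decreases up to a point $s_*\in(0.9,1)$ and increases afterwards, with $0\le\xi'\le\xi'(1)$ on $[s_*,1]$. Thus $\xi\ge\xi(1)-0.014>-0.72$ on this arc.

For $s\le-5\pi/4$ we have $|u|<0.04$. Hence the part of the arc $s<-\pi/4$ on which $\xi$ decreases is a single interval. Its left endpoint $s_{**}$ lies in $(-2.4,-2.2)$, and $0\le\xi'\le\xi'(-2.4)$ on $[-2.4,s_{**}]$. Thus $\xi\le\max\{\xi(-2.4)+0.022,\ \xi(-\pi/4)\}<-0.79$ on this arc.
\end{proof}

The force balance carries this one case to the other phases.

\begin{proposition}\label{prop2-4}
For $-\pi/4\le\varphi\le3\pi/4$, the curve $\gamma_\varphi$ is injective on $t\ge0$. For $\pi/4\le|\varphi|\le3\pi/4$, it is injective on $\R$.
\end{proposition}

\begin{proof}
The curvature is bounded, $|\gamma_\varphi-s|\le2$, and $\theta_\varphi$ decays, all uniformly in $\varphi$. The two parameters of any double point therefore lie in a fixed compact set away from the diagonal. Hence injectivity, on $t\ge0$ or on $\R$, is an open condition on $\varphi$.

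Suppose that the first assertion fails, and let $\varphi_*$ be the largest phase at which it does. Then $\varphi_*<3\pi/4$ by Lemma~\ref{lem2-3}. At $\varphi_*$ the tail lies in the closure of the right part of the strip, so it touches the middle arc tangentially. Let $\gamma(s_2)=\gamma(s_1)$ be the first contact along the tail, with $s_1$ interior to the middle arc. Subscripts $1,2$ denote values at $s_1,s_2$.

The loop $\gamma([s_1,s_2])$ is a Jordan curve. By tangency, \eqref{2-11}, and $0<\theta_1\le\pi$, its total curvature $\theta_2-\theta_1$ is $0$ or $-\pi$. The theorem of turning tangents excludes $0$ and shows that the loop runs clockwise. Thus $\mathcal A:=\oint Y\,dX>0$. Integrating \eqref{2-5} around the loop gives
\[
e^{\ii\theta_2}\bigl[\tfrac12(\kappa_1^2+\kappa_2^2)+\ii(\lambda_1+\lambda_2)\bigr]=-4\ii\mathcal A,
\qquad\text{so}\quad \lambda_1+\lambda_2=-4\mathcal A\cos\theta_2<0 .
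\]
Let $\varrho(\varphi)$ be the signed distance from $\gamma_\varphi(s_2)$ to $\mathcal M_\varphi$, positive on the right. Since $\mathbf n_2=-\mathbf n_1$ and $\sin\theta_2=-\sin\theta_1$, formula \eqref{2-4} gives
\[
\varrho'(\varphi_*)=V_1+V_2=\tfrac14(\lambda_1+\lambda_2)<0 .
\]
The tail therefore enters the left part for phases slightly larger than $\varphi_*$. This contradicts the choice of $\varphi_*$.

If $\pi/4\le\varphi\le3\pi/4$, apply the first assertion to $\varphi$ and to $\pi-\varphi$. By \eqref{2-3}, the arcs $t>\pi$ and $t<0$ lie in opposite parts of the strip, so $\gamma_\varphi$ is injective. Negative phases follow by reflection.
\end{proof}

By openness, we may fix a small $\eta\in(0,\pi/4)$ and set
\[
I:=[\pi/4-\eta,\ 3\pi/4+\eta],\qquad \mathcal K:=I\cup(-I),
\]
so that, for $\varphi\in\mathcal K$,
\begin{equation}\label{2-12}
\gamma_\varphi\text{ is injective},\qquad \sup|Y_\varphi|<2,\qquad 3\pi/4<|\theta_\varphi(0)|\le\pi .
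\end{equation}
The last property uses $\sin(\pi/4)>\tan(3\pi/16)$.

\section{The flow and its kinetic energy}\label{sec3}
The estimates of the first subsection depend only on the local geometry of the surface, so they apply to chains of any length. In the second we study the flow beneath a single fold.

\subsection{Uniform estimates and the horizontal force}
Call a unit-speed curve $\gamma$ \emph{$K$-admissible} if $|Y|\le2$, $\theta$ is $K$-Lipschitz, $X(s)\to\pm\infty$ as $s\to\pm\infty$, and
\[
|\gamma(s)-\gamma(s')|\ge|s-s'|/K\qquad\text{for all }s,s'.
\]
By compactness, the folds with $\varphi\in\mathcal K$ are admissible with a common constant. If the vertical segment below $\gamma(s)$ lies in $\Omega$, define
\[
S[\gamma](s):=\frac12\int_{-d}^{Y(s)}(\psi_x^2-\psi_y^2)(X(s),y)\,dy .
\]

\begin{lemma}\label{lem3-1}
The following statements hold for $K$-admissible curves, with $C=C(K,d)$.
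\begin{enumerate}
\item[(i)] Problem \eqref{1-1} has a unique bounded solution. It satisfies
\[
\|\nabla\psi\|_{C^{1/2}(\overline\Omega)}+\|Q[\gamma]\|_{C^{1/2}(\R)}\le C,\qquad |\nabla\psi|\le C/(1+|y|).
\]
\item[(ii)] If $\gamma^{(\nu)}\to\gamma$ locally uniformly, then $Q[\gamma^{(\nu)}]\to Q[\gamma]$ locally uniformly. If $\gamma$ is the horizontal axis and $S[\gamma^{(\nu)}](0)$ is defined, then $S[\gamma^{(\nu)}](0)\to0$.
\item[(iii)] If $Y\in H^2(\R)$, then $\psi$ minimizes the Dirichlet integral for its boundary values, and
\[
\|\nabla\psi\|_{L^2(\Omega)}+\|Q[\gamma]\|_{L^2(\R)}\le C\|Y\|_{H^2}.
\]
\item[(iv)] Whenever the right-hand side is defined,
\begin{equation}\label{3-1}
\int_{s}^{s'}Q[\gamma]\sin\theta=S[\gamma](s')-S[\gamma](s).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Perron's method gives a solution with $|\psi|\le2$. Comparison with small multiples of $\log|z-4\ii|$ shows that a harmonic function on $\Omega$ which is bounded below, and nonnegative on the boundary, is nonnegative. This proves uniqueness. There is $r=r(K,d)>0$ such that each disk $B_r(\gamma(s))$ misses the bed and meets the curve in a single $C^{1,1}$ graph with uniform bounds. The local $C^{1,1/2}$ boundary estimates \cite[Section~8.11]{GT} and the interior gradient estimate now give (i).

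In (ii), admissibility keeps distant parts of the curves out of any bounded set, and the curves converge in $C^1_{\rm loc}$. By (i), a subsequence of the harmonic functions converges, locally and with gradients up to the boundary, to a bounded solution for $\gamma$. Uniqueness identifies the limit. For the horizontal axis the limit is zero, and the claim about $S$ follows by dominated convergence.

For (iii), extend $Y$ along normals into a collar of uniform width and cut it off. The extension has Dirichlet integral at most $C\|Y\|_{H^1}^2$. The minimizer with these boundary values is bounded, by truncation, so it equals $\psi$. The local boundary estimates, Poincar\'e's inequality, and the embedding $H^2\subset C^{1,1/2}$ on intervals give
\[
|\nabla\psi(\gamma(s))|^2\le C\|\nabla\psi\|^2_{L^2(\Omega\cap B_r(\gamma(s)))}+C\|Y\|^2_{H^2(s-1,s+1)} .
\]
Integrate in $s$ and use $|Q|\le C|\nabla\psi\circ\gamma|$.

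For (iv), consider the closed form $\frac12\im[(\psi_x-\ii\psi_y)^2\,dz]$. On the surface, $\nabla\psi=e_2-q\mathbf n$ with $q:=\partial_{\mathbf n}(y-\psi)$. Hence $\psi_x-\ii\psi_y=\ii(qe^{-\ii\theta}-1)$, and the form equals $\frac12(q^2-1)\sin\theta\,ds=Q\sin\theta\,ds$. On vertical lines it is the integrand of $S$. It vanishes on the bed, and for $d=\infty$ it is $O(y^{-2})$ as $y\to-\infty$. This proves \eqref{3-1}.
\end{proof}

Suppose that an admissible curve has $Y,\theta\in L^2$. Then $Y,\theta\to0$, its translates converge to the horizontal axis, and $S$ is defined for large $|s|$. Parts (ii) and (iv) give d'Alembert's identity
\begin{equation}\label{3-2}
\int_\R Q[\gamma]\sin\theta\,ds=0 .
\end{equation}

\subsection{The kinetic energy of a fold}
For $\varphi\in\mathcal K$, let $\Omega_\varphi$ and $\psi_\varphi$ correspond to $\gamma_\varphi$, and put
\[
\Lambda(\varphi):=\int_{\Omega_\varphi}|\nabla\psi_\varphi|^2 .
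\]

\begin{lemma}\label{lem3-2}
The function $\Lambda$ extends to an even real-analytic function on a neighborhood of $[-3\pi/4-\eta,\ 3\pi/4+\eta]$. Its derivative $\mu:=\Lambda'$ satisfies
\begin{equation}\label{3-3}
\mu(\varphi)=-\frac12\int_\R Q[\gamma_\varphi]\lambda_\varphi\,ds,\qquad\varphi\in\mathcal K .
\end{equation}
\end{lemma}

\begin{proof}
Let $|\varphi|\le\pi/4$. By Proposition~\ref{prop2-4} and \eqref{2-3}, each of the halves $t\ge0$ and $t\le0$ of $\gamma_\varphi$ is injective. By \eqref{2-10}, their common endpoint is the unique lowest point of the curve, and it lies above the bed. Draw the vertical segment downward from this point. Each half, together with this segment and half of the bed if there is one, bounds a plane domain. Glue the two domains along the segment. The result is a flat surface $\Omega_\varphi$ with a locally isometric map $z:\Omega_\varphi\to\mathbb C$, and it is the ordinary fluid domain when $\gamma_\varphi$ is injective. Define $\Lambda(\varphi)$ as the least Dirichlet integral on $\Omega_\varphi$ for the boundary values in \eqref{1-1}. This agrees with the earlier definition by Lemma~\ref{lem3-1}(iii), and it is even by \eqref{2-3}.

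Fix $\varphi_0$. The free boundary of $\Omega_{\varphi_0}$ has a collar of uniform width, with normal coordinates $(s,r)$. Let $\vartheta(r)$ be a smooth cutoff in the collar with $\vartheta(0)=1$. For $\varphi$ near $\varphi_0$, the map
\[
\Phi_\varphi:=z+\vartheta(r)\bigl(\gamma_\varphi(s)-\gamma_{\varphi_0}(s)\bigr)
\]
is uniformly $C^1$-close to $z$ and lifts to a diffeomorphism from $\Omega_{\varphi_0}$ to $\Omega_\varphi$. Consequently
\[
\Lambda(\varphi)=\min_{v\in\vartheta Y_\varphi+\dot H^1_0}\int_{\Omega_{\varphi_0}}a_\varphi\nabla v\cdot\nabla v,\qquad
a_\varphi:=\det D\Phi_\varphi\,(D\Phi_\varphi)^{-1}(D\Phi_\varphi)^{-T},
\]
where $\dot H^1_0$ is the completion of $C_c^\infty(\Omega_{\varphi_0})$ in the Dirichlet norm. By \eqref{2-2}, both $a_\varphi\in L^\infty$ and $\vartheta Y_\varphi\in H^1$ are analytic in $\varphi$. The Lax--Milgram theorem and analyticity of operator inversion show that $\Lambda$ is analytic.

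Now let $\varphi_0\in\mathcal K$ and $W:=\vartheta\,\partial_\varphi\gamma_{\varphi_0}$. This field decays exponentially, and $\partial_\varphi a_\varphi=(\operatorname{div}W)\mathrm{Id}-DW-DW^T$ at $\varphi_0$. Differentiating the minimum and integrating by parts yields
\[
\Lambda'(\varphi_0)=\int_\R\bigl[|\nabla\psi|^2\,W\cdot\mathbf n+2\,W\cdot(e_2-\nabla\psi)\,\partial_{\mathbf n}\psi\bigr]ds .
\]
With $\nabla\psi=e_2-q\mathbf n$, the integrand equals $(1-q^2)V_{\varphi_0}=-2QV_{\varphi_0}$. Formulas \eqref{2-4} and \eqref{3-2} give \eqref{3-3}.
\end{proof}

The next lemma shows that $\Lambda$ is not constant. It compares a fold with a deep trough to the same fold turned upside down.

\begin{lemma}\label{lem3-3}
For every $d\in(2,\infty]$, we have $\Lambda(\pi/4)>2.5$ and $\Lambda(3\pi/4)<2.4$.
\end{lemma}

\begin{proof}
Let $\gamma:=\gamma_{\pi/4}$. By \eqref{2-10}, its deepest trough has depth $h_*$ and its crests have heights $h_j$, $j\in\Z$, where
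\[
h_*=\frac2{\cosh(\pi/4)}>1.5,\qquad h_j=\frac2{\cosh(3\pi/4+2\pi j)},\qquad \sum_jh_j^2<0.15 .
\]
Here $h_0=0.3757\ldots$, $h_{-1}=0.0787\ldots$, and the other heights sum to less than $10^{-3}$. Formula \eqref{2-2} becomes $Y=\sqrt2(e^{-s}\sin s-e^s\cos s)/|w|^2$, which is negative on $[-1,1]$. Since $|w|^2\ge e^{2|s|}/4$,
\begin{align*}
\int_\R Y_+\,ds&\le4\sqrt2\Bigl(\int_0^\infty e^{-s}\bigl[(\cos s)_-+(\sin s)_-\bigr]ds+2\int_1^\infty e^{-3s}ds\Bigr)\\
&=4\sqrt2\Bigl(\frac{e^{-\pi/2}+e^{-\pi}}{2(1-e^{-\pi})}+\frac{2e^{-3}}3\Bigr)<0.94 .
\end{align*}
Integrating \eqref{2-5} over $\R$ gives $\int Y\,dX=0$. Thus the water above $y=0$ and the air below $y=0$ have the same area $\mathcal A=\int Y_+\,dX<1$.

\smallskip\noindent\textit{The lower bound.}
The maximum principle used in Lemma~\ref{lem3-1} gives $\psi\ge y$ in $\Omega$. On the half-plane $y<0$, define $v:=\psi_-$ in the water, $v:=|y|$ in the air, and $v:=0$ below the bed. Then $v$ is continuous, vanishes on $y=0$, and has Dirichlet integral at most $\Lambda(\pi/4)+\mathcal A$. Let $v^*$ be its symmetric decreasing rearrangement in $x$. This operation does not increase the Dirichlet integral \cite{PS}. The air is open and meets every horizontal line with $-h_*<y<0$. Hence $v^*\ge|y|$ on the slit $\{x=0,\ -h_*<y<0\}$.

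Let $v_0:=\im(\sqrt{z^2+h_*^2}-z)$, with the square root asymptotic to $z$. This function vanishes on $y=0$ and equals $|y|$ on the slit. Moreover, $-\Delta v_0$ is the measure $2|y|(h_*^2-y^2)^{-1/2}dy$ on the slit. Therefore
\[
\int\nabla v^*\cdot\nabla v_0\ge\int_0^{h_*}\frac{2y^2\,dy}{\sqrt{h_*^2-y^2}}=\frac{\pi h_*^2}2=\int|\nabla v_0|^2 .
\]
By the Cauchy--Schwarz inequality, $\Lambda(\pi/4)\ge\pi h_*^2/2-\mathcal A>2.5$.

\smallskip\noindent\textit{The upper bound.}
We have $\gamma_{-3\pi/4}=\bar\gamma$. Thus $\Lambda(3\pi/4)=\Lambda(-3\pi/4)$ is the least Dirichlet integral over the air above $\gamma$, among functions that equal $y$ on the curve and vanish for $y\ge d$. Define the $1$-Lipschitz envelope
\[
E(x):=\sup_s\bigl(Y(s)-|x-X(s)|\bigr)_+ .
\]
For $y>0$, the set $\{Y>y\}$ consists of one interval for each $j$ with $h_j>y$. The set $\{E>y\}$ is a union of at most that many intervals, of total length at most $|\{Y>y\}|+2\sum_j(h_j-y)_+$. The layer-cake and coarea formulas give
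\[
\int E\,dx\le\int Y_+\,ds+\sum_jh_j^2,\qquad \int E(E')^2dx\le\int E|E'|\,dx\le\sum_jh_j^2 .
\]
Use the test function $v:=\min\{y,\frac12(3E(x)-y)_+\}$. It equals $y$ where $y\le E(x)$, and in particular on the curve and in the water. It vanishes for $y\ge3h_0$, and $3h_0<d$. The two regions of area $\mathcal A$ carry equal Dirichlet integrals, so
\[
\Lambda(3\pi/4)\le\int_{y>0}|\nabla v|^2=\frac32\int E\,dx+\frac92\int E(E')^2dx<\frac32+6\cdot0.15=2.4 .\qedhere
\]
\end{proof}

Set
\begin{equation}\label{3-4}
G(\alpha):=e^{-2\alpha}\mu(\alpha).
\end{equation}
The analytic functions $\mu$ and $G$ vanish at $0$, since $\Lambda$ is even. They do not vanish identically, by Lemma~\ref{lem3-3}. Neither is constant, and therefore
\begin{equation}\label{3-5}
\mu'G'\ \text{ has finitely many zeros in }\mathcal K .
\end{equation}

\section{Reduction for chains of folds}\label{sec4}
We cut the sheet at one point near each fold and solve \eqref{2-6} on the pieces, with height and inclination prescribed at the cuts. The remaining equations express the continuity of $H_1$ and $H_2$.

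\subsection{The complementary equations}
Fix $L>0$. A \emph{configuration} consists of an integer $N\ge2$, phases $\varphi_1,\dots,\varphi_N\in\mathcal K$, and gaps $\ell_1,\dots,\ell_{N-1}$ with
\begin{equation}\label{4-1}
|\ell_j-\log\eps^{-1}|\le L .
\end{equation}
Its centers are determined by $s_{j+1}-s_j=\ell_j$ and $s_1+s_2=0$. With $R$ from Lemma~\ref{lem2-2}, define the nodes and the approximate solution by
\[
\sigma_j:=s_j+R\sgn\varphi_j,\qquad U^0:=\sum_{j=1}^NU_{\varphi_j}(\cdot-s_j).
\]
In this section, constants and smallness conditions on $\eps$ may depend on $L$. They never depend on $N$ or on the configuration.

\begin{lemma}\label{lem4-1}
Fix $C_0>0$, and let $\eps$ be sufficiently small. For every configuration and every $f\in C(\R)\cap L^2(\R)$ with $|f|\le C_0$, there is a unique $U$ that solves \eqref{2-6} away from the nodes and satisfies
\[
\Pi U(\sigma_j\pm)=\Pi U_{\varphi_j}(\sigma_j-s_j),\qquad \|U-U^0\|_{L^\infty}\le\eps^{1/2}.
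\]
It obeys
\begin{equation}\label{4-2}
\|U-U^0\|_{L^\infty}\le C\eps,\qquad \|U\|_{L^2}\le C\bigl(\sqrt N+\eps\|f\|_{L^2}\bigr).
\end{equation}
For fixed $\eps$ and $N$, convergence of the configurations and locally uniform convergence of $f$ imply locally uniform convergence of $U$ away from the nodes.

The curve $\gamma(s):=\int_0^s\cos\theta+\ii Y(s)$ is $K$-admissible, with $K$ independent of $L$, $C_0$, and $N$. The quantity $S[\gamma]$ is defined wherever the distance to the centers exceeds $50$.
\end{lemma}

\begin{proof}
We begin with the linear equation $v'=DF(U_\varphi)v$ on either half-line ending at $\pm R$. Its coefficient converges exponentially to the hyperbolic matrix $DF(0)$. It therefore has an exponential dichotomy \cite{Co}, uniformly in $\varphi$, and its bounded solutions form a two-dimensional space. By \eqref{2-8}, this space is spanned by $U_\varphi'$ and $\partial_\varphi U_\varphi$, and evaluation of $\Pi v$ at the endpoint maps it isomorphically onto $\R^2$. Consequently, the inhomogeneous equation with $\Pi v=0$ at the endpoint has a Green kernel bounded by $Ce^{-|s-s'|/2}$. Its solution operator is bounded on $L^\infty$ and on $L^2$.

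On an unbounded piece, let $W$ be the translate of the adjacent fold. On $J=[\sigma_j,\sigma_{j+1}]$, let
\[
W:=U_{\varphi_j}(\cdot-s_j)+U_{\varphi_{j+1}}(\cdot-s_{j+1}).
\]
On each piece $|W-U^0|\le C\eps$, by \eqref{4-1} and summation of a geometric series. We claim that, for small $\eps$,
\begin{equation}\label{4-3}
\|v\|_{L^\infty(J)}\le C\bigl(\|v'-DF(W)v\|_{L^\infty(J)}+|\Pi v(\sigma_j)|+|\Pi v(\sigma_{j+1})|\bigr).
\end{equation}
Otherwise there is a sequence with $\eps\to0$ along which $\|v\|_{L^\infty}=1$ and the bracket tends to zero. Translate a maximum point of $|v|$ to the origin and pass to a subsequence. If this point stays at bounded distance from a node, the limit is a nonzero bounded solution of a half-line problem above, with $\Pi v=0$ at the endpoint. If not, the limit is a nonzero bounded solution of $v'=DF(0)v$ on $\R$. Both are impossible, so \eqref{4-3} holds. The linear problem on $J$ imposes four conditions on a four-dimensional space. Hence \eqref{4-3} also gives its solvability.

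The function $W$ satisfies the conditions at the nodes up to $O(\eps)$. Moreover, on $J$,
\[
|W'-F(W)|\le C|U_{\varphi_j}(\cdot-s_j)|\,|U_{\varphi_{j+1}}(\cdot-s_{j+1})|\le C\eps .
\]
On the unbounded pieces both errors vanish. The contraction principle for $v=U-W$, in the ball of radius $2\eps^{1/2}$, now gives existence, uniqueness, and the first bound in \eqref{4-2}. On an unbounded piece, the iterates starting from zero satisfy
\[
\|v_{\nu+1}\|_{L^2}\le C\eps\|f\|_{L^2}+\tfrac12\|v_\nu\|_{L^2}.
\]
Each bounded piece contributes at most $C(1+\eps^2\ell_j)\le C$ to $\|U\|_{L^2}^2$. This proves the second bound. Continuous dependence follows from the Arzel\`a--Ascoli theorem and uniqueness.

The functions $Y$ and $\theta$ are continuous across the nodes, so $\gamma'=e^{\ii\theta}$. For small $\eps$, \eqref{2-12} and \eqref{4-2} give $|Y|\le2$ and an absolute bound for $|\theta'|$. Outside the intervals $[s_j-3,s_j+3]$ we have $\cos\theta\ge\frac12$. Hence, for small $\eps$ and $s'-s\ge40$,
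\[
X(s')-X(s)\ge\frac{s'-s}2-9\Bigl(1+\frac{s'-s+6}{\min_j\ell_j}\Bigr)\ge\frac{s'-s}4 .
\]
On every interval of length $40$, the function $\theta$ is within $C\eps^{1/2}$ of a single $\theta_{\varphi_j}(\cdot-s_j)$. The chord bound of that fold then holds for $\gamma$ on the interval, with twice the constant. This proves admissibility. If $s$ is at distance more than $50$ from the centers, the same bounds show that $X(s')\ne X(s)$ for all $s'\ne s$. Thus $S[\gamma](s)$ is defined.
\end{proof}

We now take $C_0$ to be the constant in Lemma~\ref{lem3-1}(i) for this $K$. Define
\[
\mathcal Q_N:=\bigl\{f:\ \|f\|_{C^{1/2}(\R)}\le C_0,\ \|f\|_{L^2(\R)}\le C_1\sqrt N\bigr\}.
\]
This set is convex, and compact in the topology of locally uniform convergence. Since $\|Y\|_{H^2}\le C\|U\|_{L^2}$, Lemma~\ref{lem3-1}(iii) and \eqref{4-2} give
\[
\|Q[\gamma]\|_{L^2}\le C_2(1+\eps C_1)\sqrt N\qquad\text{for }f\in\mathcal Q_N,
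\]
with $C_2$ independent of $C_1$. Choose $C_1:=2C_2$ and $\eps\le1/C_1$. Then $Q[\gamma]\in\mathcal Q_N$. By Lemma~\ref{lem3-1}(ii), $Q[\gamma]$ depends continuously on $f$ and on the configuration.

\subsection{The reduced equations}
Put $\tau_j:=(s_j+s_{j+1})/2$ for $1\le j<N$, and
\[
\tau_0:=s_1-\tfrac12\log\eps^{-1},\qquad \tau_N:=s_N+\tfrac12\log\eps^{-1}.
\]
For $f\in\mathcal Q_N$, with $U$ and $\gamma$ from Lemma~\ref{lem4-1}, define
\begin{align*}
A_j&:=\frac{H_1(U(\tau_j))-H_1(U(\tau_0))}\eps-\int_{\tau_0}^{\tau_j}Q[\gamma]\sin\theta\,ds,&&1\le j<N,\\
B_j&:=\frac{H_2(U(\tau_j))-H_2(U(\tau_{j-1}))}\eps+\frac12\int_{\tau_{j-1}}^{\tau_j}Q[\gamma]\lambda\,ds,&&1\le j\le N.
\end{align*}
These are continuous functions of $f$ and the configuration. The integrals contain $Q[\gamma]$ rather than $f$, so we can evaluate them for every $f\in\mathcal Q_N$.

Given integers $m_j$, write
\begin{equation}\label{4-4}
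\ell_j=m_j\pi+x_j-\varphi_j+\varphi_{j+1},
\end{equation}
and set
\begin{equation}\label{4-5}
b_m:=-256\,\eps^{-1}(-e^{-\pi})^m,\qquad \zeta_j:=b_{m_j}e^{\varphi_j-\varphi_{j+1}-x_j}.
\end{equation}
We also put $\zeta_0=\zeta_N=x_0=x_N=0$.

\begin{proposition}\label{prop4-2}
As $\eps\to0$, uniformly in $N$, $j$, $f\in\mathcal Q_N$, and the configuration,
\begin{align}
A_j&=\zeta_j\sin x_j+o(1),\label{4-6}\\
B_j&=\zeta_j\cos x_j-\zeta_{j-1}\cos x_{j-1}-\mu(\varphi_j)+o(1).\label{4-7}
\end{align}
If $\eps$ is small, $f=Q[\gamma]$, and all $A_j$ and $B_j$ vanish, then $\gamma$ is a solitary wave of speed $\eps^{1/2}$.
\end{proposition}

\begin{proof}
At each $\tau_j$ we have $|U|\le C\eps^{1/2}$, and $|DH(U)|\le C|U|$ near zero. Thus \eqref{4-2}, \eqref{2-9}, and $H(U_\varphi)=0$ give
\[
H(U(\tau_j))=\eps\zeta_j(\sin x_j+\ii\cos x_j)+O(\eps^{3/2}),\qquad0\le j\le N .
\]

To estimate the integrals uniformly, take any sequence with $\eps\to0$ and arbitrary choices of $N$, $j$, $f$, and the configuration. The translates $\gamma(\tau_j+\cdot)-X(\tau_j)$ converge locally to the horizontal axis, and so do those at $\tau_0$. By Lemma~\ref{lem3-1}(ii) and (iv),
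\[
\int_{\tau_0}^{\tau_j}Q[\gamma]\sin\theta\,ds=S[\gamma](\tau_j)-S[\gamma](\tau_0)\longrightarrow0,
\]
however many folds lie between the endpoints. This proves \eqref{4-6}.

After passing to a subsequence, $\varphi_j\to\varphi\in\mathcal K$. The curves $\gamma(s_j+\cdot)$ then converge locally to $\gamma_\varphi$, after horizontal translation. Hence $Q[\gamma](s_j+\cdot)\to Q[\gamma_\varphi]$ locally uniformly and boundedly. The interval $[\tau_{j-1},\tau_j]$ has length $O(\log\eps^{-1})$, and on it
\[
|\lambda-\lambda_{\varphi_j}(\cdot-s_j)|\le C\eps^{1/2}.
\]
By dominated convergence and \eqref{3-3}, the integral term in $B_j$ tends to $-\mu(\varphi)$. Since $\mu$ is continuous, \eqref{4-7} follows.

Suppose now that $f=Q[\gamma]$, and write $[\,\cdot\,]_j$ for the jump at $\sigma_j$. By \eqref{2-7},
\[
\eps A_j=\sum_{i\le j}[H_1]_i,\qquad \eps B_j=[H_2]_j .
\]
If all these quantities vanish, the only jump of $H$ that could remain is $[H_1]_N$. On the unbounded pieces $U\in H^1$, so $U\to0$ at infinity. Hence \eqref{2-7} and \eqref{3-2} give
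\[
\sum_{j=1}^N[H_1]_j=-\eps\int_\R Q[\gamma]\sin\theta\,ds=0 .
\]
Thus $Y$, $\theta$, $H_1$, and $H_2$ are continuous at every node. Both one-sided values of $U$ at $\sigma_j$ are within $C\eps$ of $U_{\varphi_j}(\sigma_j-s_j)$. By \eqref{2-8} and the inverse function theorem, applied uniformly over $\mathcal K$, they coincide.

It follows that $U\in H^1(\R)$ solves \eqref{1-2}. In particular $Y\in H^4$ and $\theta\in H^3$. Alternating \eqref{1-2} with the Schauder estimates for \eqref{1-1} shows that the solution is smooth. The curve is admissible, hence injective and above the bed. Finally, $\nabla\psi$ is square integrable and uniformly H\"older continuous, so it tends to zero at infinity.
\end{proof}

\section{Solution of the reduced equations}\label{sec5}
For an isolated reflected pair, with phases $\alpha$ and $-\alpha$, the limits of \eqref{4-6}--\eqref{4-7} are solved by $x_1=0$ and $G(\alpha)=b_m$. We first solve this scalar equation at every speed. We then join copies of the pair by weak links.

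\subsection{The balance for one pair}

\begin{lemma}\label{lem5-1}
There are compact sets $\mathcal B_\pm\subset\operatorname{int}G(\pm I)\setminus\{0\}$ such that, for every $\eps>0$, some $m\in\Z$ satisfies $b_m\in\mathcal B_+\cup\mathcal B_-$.
\end{lemma}

\begin{proof}
The numbers $b_m$ form an orbit of multiplication by $-e^\pi$ on $\R\setminus\{0\}$. The space of orbits is compact, and the projection onto it is open. By a finite covering, it suffices to show that every orbit meets the interior of $G(I)$ or of $G(-I)$. Both sets are nondegenerate intervals, by \eqref{3-5}.

Suppose that an orbit misses both interiors. Since it accumulates at zero from both sides, $G$ has no zero on $I$. Choose $b$ in the orbit with the sign of $G$ on $I$. As $\mu$ is odd, $G(-\alpha)=-e^{4\alpha}G(\alpha)$. The functions
\[
g_1(\alpha):=\log\frac{G(\alpha)}b,\qquad g_2(\alpha):=\log\frac{G(-\alpha)}{-e^\pi b}=g_1(\alpha)+4\alpha-\pi
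\]
are therefore defined on $I$, and the interiors of their ranges miss $2\pi\Z$. Each range lies in a closed interval between consecutive multiples of $2\pi$. Hence $g_2-g_1$ takes its values in $[2\pi(j-1),2\pi(j+1)]$ for some integer $j$. But on $I$ the function $4\alpha-\pi$ takes values below $0$ and above $2\pi$. This forces $0<j<1$, a contradiction.
\end{proof}

For each $\eps$, fix such an integer $m$ and write $b:=b_m$. By compactness, $m\pi=\log\eps^{-1}+O(1)$. Let $\mathcal Z$ be the set of $\alpha\in\mathcal K$ for which $G(\alpha)\ne0$ and either $\alpha\in\partial\mathcal K$ or $\mu'(\alpha)G'(\alpha)=0$. It is finite, by \eqref{3-5}. Define
\begin{equation}\label{5-1}
\mathcal E:=\Bigl\{\log\frac{256}{|G(\alpha)|}:\alpha\in\mathcal Z\Bigr\}+\pi\Z .
\end{equation}

\subsection{Construction of the waves}

\begin{proof}[Proof of Theorem~\ref{thm1-1}]
Suppose that $\dist(\log\eps,\mathcal E)\ge\delta$, and choose $\alpha_*\in\mathcal K$ with $G(\alpha_*)=b$. Then $\log(256/|G(\alpha_*)|)=\log\eps+m\pi$. Hence $\alpha_*$ belongs to the compact set
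\[
\Bigl\{\alpha\in\mathcal K:\ G(\alpha)\in\mathcal B_+\cup\mathcal B_-,\ \dist\Bigl(\log\frac{256}{|G(\alpha)|},\mathcal E\Bigr)\ge\delta\Bigr\}.
\]
This set depends only on $\delta$ and $d$. It lies in the interior of $\mathcal K$, and $\mu'G'\ne0$ on it.

Define
\[
P(\alpha,\beta):=\bigl(be^{\alpha+\beta}-\mu(\alpha),\ \mu(\beta)-be^{\alpha+\beta}\bigr),\qquad T:=DP(\alpha_*,\alpha_*).
\]
Then $P(\alpha_*,\alpha_*)=0$. With all functions evaluated at $\alpha_*$,
\[
T=\begin{pmatrix}\mu-\mu'&\mu\\-\mu&\mu'-\mu\end{pmatrix},\qquad \det T=\mu'(2\mu-\mu')=-e^{2\alpha_*}\mu'G' .
\]
Thus $T^{-1}$ is bounded in terms of $\delta$.

Let $r\in(0,1/3)$ be small, and choose a positive integer $M$ with $e^{-M\pi}\le r^2$. Given $k\in\{0,1\}^{n-1}$, put $N:=2n$ and
\[
\varphi_{2i-1}:=\alpha_i,\qquad\varphi_{2i}:=-\beta_i,\qquad m_{2i-1}:=m,\qquad m_{2i}:=m+M+2k_i .
\]
We let the parameters vary in the compact convex set
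\[
\mathcal P:=\bigl\{|(\alpha_i,\beta_i)-(\alpha_*,\alpha_*)|\le r\ \text{ for }1\le i\le n,\quad |x_j|\le r^2\ \text{ for }1\le j<N\bigr\}.
\]
For small $r$ the phases lie in $\mathcal K$. The gaps \eqref{4-4} satisfy \eqref{4-1} with $L$ depending only on $M$ and $d$. By \eqref{4-5}, all the numbers $|\zeta_j|$, $1\le j<N$, have a positive lower bound depending only on $M$ and $d$. Moreover,
\[
\zeta_{2i-1}\cos x_{2i-1}=be^{\alpha_i+\beta_i}+O(r^2),\qquad \zeta_{2i}=O(r^2).
\]
Since $\mu$ is odd, \eqref{4-7} becomes
\[
(B_{2i-1},B_{2i})=P(\alpha_i,\beta_i)+O(r^2)+o(1).
\]
The constants in $O(r^2)$ are independent of $r$, $M$, and the word. For fixed $r$ and $M$, the term $o(1)$ is uniform in the word and in its length.

Consider the continuous map on $\mathcal Q_N\times\mathcal P$ given by
\begin{equation}\label{5-2}
f\mapsto Q[\gamma],\qquad x_j\mapsto x_j-\frac{A_j}{\zeta_j},\qquad(\alpha_i,\beta_i)\mapsto(\alpha_i,\beta_i)-T^{-1}(B_{2i-1},B_{2i}).
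\end{equation}
By Taylor's formula, the image of $(\alpha_i,\beta_i)$ lies within $C(\delta)r^2+o(1)$ of $(\alpha_*,\alpha_*)$. By \eqref{4-6}, the image of $x_j$ is $x_j-\sin x_j+o(1)$. First fix $r$ so that $C(\delta)r\le\frac12$, then fix $M$, and finally take $\eps<c_\delta^2$ with $c_\delta$ small. With these choices, which do not involve $n$ or $k$, the map \eqref{5-2} sends $\mathcal Q_N\times\mathcal P$ into itself.

The Schauder--Tychonoff theorem gives a fixed point. There $f=Q[\gamma]$ and all $A_j$ and $B_j$ vanish. Proposition~\ref{prop4-2} yields a solitary wave $\gamma^k$. Part (i) follows from \eqref{4-1}, \eqref{4-2}, and \eqref{2-12}.

We next recover the word from the wave. By \eqref{4-4},
\[
\bigl|\ell_{2i}-(m+M)\pi-2\alpha_*-2\pi k_i\bigr|\le3r<1 .
\]
The numbers $m$, $M$, and $\alpha_*$ do not depend on the word. Hence gaps carrying different letters differ by more than $2\pi-2>4$. By (i) and the inequality $4/\cosh2<\pi/2$, the set $\{|\theta|\ge\pi/2\}$ contains every center and lies within distance $2$ of the centers.

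If $\gamma^k$ and $\gamma^{k'}$ are translates, their inclinations agree after a shift of arclength. They then have equally many centers, and corresponding centers differ by at most $2$. Corresponding gaps differ by at most $4$, so $k=k'$. This proves (ii). If $\gamma^k$ is symmetric, then $|\theta|$ is even about some point. The same argument gives $|\ell_j-\ell_{2n-j}|\le4$, and so $k_i=k_{n-i}$ for all $i$. This proves (iii).

Finally, since $\mathcal E$ is finite modulo $\pi$, the set of $c\in(0,\bar c)$ with $\dist(\log c^2,\mathcal E)<\delta$ has measure at most $C\delta\bar c$ for $\delta\le1$. Letting $\bar c\to0$ and then $\delta\to0$ gives the assertion about density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1-2}]
Take $N=2$, $\varphi_1=\alpha$, $\varphi_2=-\alpha$, and $m_1=m$, and restrict $\mathcal Q_2$ to even functions. The centers and nodes are symmetric about zero. By \eqref{2-3} and the uniqueness in Lemma~\ref{lem4-1}, $Y$ and $\kappa$ are even, while $\theta$ and $\lambda$ are odd. Thus $\gamma$ is symmetric, $Q[\gamma]$ and $H(U)$ are even, and $B_2=-B_1$. For $|x_1|\le r$, Proposition~\ref{prop4-2} gives
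\[
A_1=\zeta_1\sin x_1+o(1),\qquad B_1=e^{2\alpha}\bigl(b-G(\alpha)\bigr)+O(r)+o(1).
\]

Suppose that $b\in\mathcal B_\pm$. Let $J\subset\pm I$ be the interval joining a maximum point and a minimum point of $G$ on $\pm I$. At its endpoints, $b-G$ has opposite signs and is bounded away from zero, uniformly for $b\in\mathcal B_\pm$. Choose $r$ and then $\eps$ small. There is then a sign $\varsigma$ such that $\varsigma B_1>0$ at the left endpoint of $J$ and $\varsigma B_1<0$ at the right endpoint, for all even $f\in\mathcal Q_2$ and $|x_1|\le r$.

Map $f$ and $x_1$ as in \eqref{5-2}, and send $\alpha\in J$ to the point of $J$ nearest to $\alpha+\varsigma B_1$. This is a continuous map of a compact convex set into itself, so it has a fixed point. By the choice of $\varsigma$, the value of $\alpha$ there is not an endpoint of $J$. Therefore $B_1=B_2=0$, as well as $A_1=0$ and $f=Q[\gamma]$. Proposition~\ref{prop4-2} gives a symmetric solitary wave. The stated estimates and the overhang follow from \eqref{4-1}, \eqref{4-2}, and \eqref{2-12}.
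\end{proof}

\end{document}
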